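\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diver}{div}
\newcommand{\df}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[Horizons and the Bernstein problem]{Horizons and the Bernstein problem for\\ prescribed mean curvature in Killing submersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 MSC: Primary 53C42, 53A10; Secondary 53C50, 35B08}

\begin{abstract}
We classify the entire spacelike graphs with prescribed mean curvature $H$, where $\inf H>0$, in uniformly stationary spacetimes of any dimension satisfying the timelike convergence condition. Each graph is determined by its past Cauchy horizon, and every horizon without lightlike lines occurs. No upper bound on $H$ or on its derivatives is required. This extends the classification of Treibergs, Choi--Treibergs and Bonsante--Seppi--Smillie from constant to variable mean curvature, and from flat to curved spacetimes. Through the twin correspondence, it solves the Bernstein problem for minimal graphs in every unit Killing submersion over a complete plane of non-negative curvature whose bundle curvature is bounded away from zero. We also extend the Cheng--Yau completeness theorem to three-dimensional Lorentzian unit Killing submersions with bounded bundle curvature satisfying the null convergence condition.
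\end{abstract}

\maketitle

\section{Introduction}

Spacelike hypersurfaces with positive mean curvature are the natural slices of a spacetime that reach lightlike infinity. They serve as hyperboloidal initial data in general relativity, and they link Lorentzian geometry with harmonic maps and minimal surfaces. Their Dirichlet problem on compact regions has been understood since the work of Bartnik and Simon \cite{BS,Bar}. The corresponding global question is the Bernstein problem, which asks for all the entire solutions. The purpose of this paper is to answer it, for variable mean curvature, in a large class of spacetimes with a timelike Killing vector field.

Calabi \cite{Cal} and Cheng and Yau \cite{CY} showed that entire maximal graphs in the Lorentz--Minkowski space $\LL^{n+1}$ are hyperplanes. When the mean curvature is a positive constant, the answer is very different. Treibergs \cite{Tre} and Choi and Treibergs \cite{CT} constructed infinite-dimensional families of entire graphs, and Bonsante, Seppi and Smillie \cite{BSS} completed the classification: there is exactly one such graph for each regular domain in the sense of \cite{Bon}. Their proof uses explicit solutions as barriers, and the Omori--Yau maximum principle, which is available because these graphs are complete and have Ricci curvature bounded from below \cite{CY}.

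Less is known beyond this situation:
\begin{itemize}
\item For non-constant $H$ in $\LL^{n+1}$, Ren, Wang and Xiao \cite{RWX} obtained solutions asymptotic to $\mathcal C^2$ perturbations of the light cone, under structural assumptions on the data. Del Prete, Lee and Manzano \cite{DLM} proved that entire graphs exist in $\LL^3$ if $H$ and its gradient are bounded. These results do not describe the set of all solutions.
\item In curved spacetimes, Andersson and Iriondo \cite{AI} constructed hypersurfaces of constant mean curvature reaching lightlike infinity when the metric is asymptotic to Schwarzschild's. A full classification for constant mean curvature in the anti--de Sitter space is due to Trebeschi \cite{Treb}.
\end{itemize}

There is a parallel Riemannian story. Fern\'andez and Mira \cite{FM} classified the entire minimal graphs of the Heisenberg space by means of holomorphic quadratic differentials. Lee and Manzano \cite{LM} extended Calabi's duality to a twin correspondence between graphs with mean curvature $H$ in the Riemannian unit Killing submersion $\EE^3(M,\tau)$, with base $M$ and bundle curvature $\tau$, and spacelike graphs with mean curvature $\tau$ in the Lorentzian one $\LL^3(M,H)$. This duality explains the theorem of Fern\'andez and Mira \cite{Man}, and its non-unitary version has recently produced many entire minimal graphs in $\mathrm{Sol}_3$ \cite{DMS}. In both applications the twin surface has constant mean curvature in a space form. For general $M$ and $\tau$ there is no holomorphic differential, and, as far as we know, no Lorentzian classification that could be transferred.

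We provide such a classification. Consider a complete non-compact Riemannian manifold $(M^n,g)$ and the stationary spacetime
\begin{equation}\label{eq:metric}
\LL=\bigl(M\times\R,\ \mu^2\bigl(g-(\df t-\omega)^2\bigr)\bigr),
\end{equation}
where the function $\mu$ lies between two positive constants and the $1$-form $\omega$ satisfies $\sup|\omega|<1$. A \emph{horizon} is an entire achronal graph ruled by future lightlike rays, and it is \emph{regular} if it contains no whole lightlike line. Assume that $\Ric\geq0$ on timelike vectors, and let $H\in\mathcal C^\infty(M)$ satisfy $\inf H>0$. Our main result (Theorem~\ref{thm:main}) states that \emph{taking the past Cauchy horizon is a homeomorphism from the space of entire spacelike graphs with mean curvature $H$ onto the space of regular horizons}. In particular, the moduli space does not depend on $H$. A negative lower bound on the Ricci curvature is allowed if $\inf H$ is large enough.

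The theorem applies to the Lorentzian product $M\times\R$ over any complete non-compact manifold with non-negative Ricci curvature. In $\LL^{n+1}$, it says that the solutions $u$ are parametrized by their asymptotic values $\lim_{r\to\infty}(r-u(re))$, which form an arbitrary lower semicontinuous function on $\mathbb S^{n-1}$ that is finite at two or more points (Corollary~\ref{cor:mink}). It also yields rigidity: over a paraboloid, for instance, there is exactly one solution up to vertical translations (Corollary~\ref{cor:rot}). On the Riemannian side, it classifies the entire minimal graphs in $\EE^3(M,\tau)$ whenever $K_M\geq0$ and $\inf|\tau|>0$. This covers generalized Heisenberg spaces with non-constant bundle curvature (Corollary~\ref{cor:twin}).

Section~\ref{sec:prelim} introduces horizons. Section~\ref{sec:comparison} contains the central step, a comparison principle (Theorem~\ref{thm:comparison}). Our graphs need not be convex or complete, so the Omori--Yau principle is not available. Instead, we show that a graph can be approximated by a uniformly spacelike one wherever it stays away from its horizon. This bounds the fluxes of two solutions in $L^1$ on the region between them, and an iteration on level sets shows that this region is empty. The distance bound behind the argument comes from Hawking's singularity theorem, and it plays the role that cosmological time has in \cite{ABBZ,BSS}. The approximation resembles the strict subsolutions of weak KAM theory \cite{FS}. Fluxes and volume growth are classical tools for Riemannian graphs \cite{CK,PRS}, whose flux is bounded a priori.

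In Section~\ref{sec:entire} we combine the comparison principle with Bartnik's local theory \cite{Bar} to obtain the classification. Finally, Section~\ref{sec:complete} shows that entire spacelike graphs with bounded mean curvature in $\LL^3(M,\tau)$ are complete, provided that $\tau$ is bounded and $K_M+4\tau^2\geq2|\nabla\tau|$. For constant mean curvature, this was known in $\LL^3$ \cite{CY} and in the anti--de Sitter space \cite[Theorem~12]{LM}, \cite{Treb}.

\section{Preliminaries on Killing submersions and horizons}\label{sec:prelim}

Let $(M,g)$ be a connected, complete, non-compact Riemannian manifold of dimension $n\geq2$. Let $\mu$ be a smooth positive function and $\omega$ a smooth $1$-form on $M$, and let $\LL$ be given by \eqref{eq:metric}. The fibers of $\pi:\LL\to M$ are the orbits of the future timelike Killing vector field $\xi=\partial_t$. Norms, gradients, divergences, volumes and the distance $d$ on $M$ refer to $g$, and we identify $\omega$ with a vector field. We write $B_R$ for the ball of radius $R$ about a fixed point $o\in M$.

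\begin{definition}[\textbf{Admissible spacetimes}]
We say that $\LL$ is \emph{uniform} if
\[0<\inf\mu\leq\sup\mu<\infty\qquad\text{and}\qquad\|\omega\|:=\sup|\omega|<1.\]
Given $k\geq0$, we say that $\LL$ is \emph{$k$-admissible} if it is uniform and $\Ric(N,N)\geq-nk^2$ for every unit timelike vector $N$.
\end{definition}

\begin{example}[\textbf{Products and unit Killing submersions}]\label{ex:admissible}
The product $M\times\R$, for which $\mu=1$ and $\omega=0$, is $0$-admissible if $\Ric_M\geq0$.

If $M$ is a simply connected surface, $\mu=1$ and $\df\omega=-2\tau\,\df A$, then $\LL$ is the space $\LL^3(M,\tau)$ of \cite{LM}. We call this space uniform if some such $\omega$ has $\|\omega\|<1$. Write a future unit timelike vector as $N=W\xi+Z$, with $Z$ horizontal and $|Z|^2=W^2-1$. The curvature tensor computed in \cite[Section~2]{DLM} gives
\begin{align*}
\Ric(N,N)&=2\tau^2+(K_M+4\tau^2)|Z|^2\pm2W\langle Z,J\nabla\tau\rangle,\\
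\overline K(N^\perp)&=-\tau^2+(K_M+4\tau^2)W^2\pm2W\langle Z,J\nabla\tau\rangle,
\end{align*}
where $\overline K$ is the sectional curvature, $J$ is a rotation by a right angle, and the sign depends on the orientation. Hence $\Ric\geq0$ on lightlike vectors if and only if
\begin{equation}\label{eq:NCC}
K_M+4\tau^2\geq2|\nabla\tau|.
\end{equation}
Since $2|Z|(W-|Z|)\leq1$, this condition implies
\begin{equation}\label{eq:curv}
\Ric(N,N)\geq-|\nabla\tau|\qquad\text{and}\qquad\overline K(N^\perp)\geq-\tau^2.
\end{equation}
\end{example}

From here to the end of Section~\ref{sec:entire}, the spacetime $\LL$ is $k$-admissible.

We identify functions $u:M\to\R$ with their graphs and write $\sigma_u=\nabla u-\omega$. We call $u$ \emph{achronal} if it is locally Lipschitz and $|\sigma_u|\leq1$ almost everywhere. We call it \emph{spacelike} on an open set if it is smooth and $|\sigma_u|<1$ there, and \emph{entire spacelike} if this set is $M$. The mean curvature $H$ of a spacelike graph with respect to its future unit normal is given by
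\begin{equation}\label{eq:H}
\diver X_u=n\mu^{n+1}H,\qquad X_u=\mu^nW_u\sigma_u,\qquad W_u=\frac1{\sqrt{1-|\sigma_u|^2}}.
\end{equation}
Achronal functions are $2$-Lipschitz. Each achronal $u$ is a locally uniform limit of entire spacelike functions: if $0<\lambda<1$, then $|\sigma_{\lambda u}|\leq\lambda+(1-\lambda)\|\omega\|<1$, and it suffices to mollify $\lambda u$ using a partition of unity.

Let $\ell(\gamma)$ denote the length of a Lipschitz path $\gamma$ in $M$. A curve $(\gamma,t)$ in $\LL$ is future causal if and only if $t'\geq|\gamma'|+\omega(\gamma')$. In particular $t'\geq(1-\|\omega\|)|\gamma'|$, so the level sets of $t$ are Cauchy hypersurfaces and $\LL$ is globally hyperbolic. Its causal structure is encoded in the non-symmetric Fermat distance (see \cite{CJS})
\[D(x,y)=\min\Bigl\{\ell(\gamma)+\int_\gamma\omega\ :\ \gamma\text{ goes from }x\text{ to }y\Bigr\}.\]
The minimum exists by the Arzel\`a--Ascoli theorem, and $(1-\|\omega\|)d\leq D\leq2d$. The point $(y,t_1)$ lies in the causal future of $(x,t_0)$ if and only if $t_1-t_0\geq D(x,y)$, and in its chronological future if and only if this inequality is strict. A function $u$ is achronal if and only if $u(y)-u(x)\leq D(x,y)$ for all $x,y$. If $u$ is entire spacelike, the inequality is strict for $x\neq y$.

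\begin{definition}[\textbf{Horizons}]
A curve $\gamma:I\to M$ is \emph{calibrated} by an achronal function $u$ if
\[u(\gamma(s'))-u(\gamma(s))=D(\gamma(s),\gamma(s'))=s'-s\qquad\text{for all }s\leq s'\text{ in }I.\]
It is a \emph{ray} if $I=[0,\infty)$ and a \emph{line} if $I=\R$. A \emph{horizon} is an achronal function $\psi$ such that a ray calibrated by $\psi$ starts at each point of $M$. A horizon is \emph{regular} if it calibrates no line.
\end{definition}

Calibrated curves are the projections of the lightlike geodesics contained in the graph, so this is the usual notion of horizon \cite{CDGH}. By the triangle inequality, a concatenation of calibrated curves is calibrated. By the Arzel\`a--Ascoli theorem, a locally uniform limit of horizons is a horizon. To each achronal function $u$ we associate
\begin{equation}\label{eq:psi}
\psi_u(x)=\limsup_{y\to\infty}\bigl(u(y)-D(x,y)\bigr)\in[-\infty,u(x)].
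\end{equation}

\begin{lemma}[\textbf{The horizon of a graph}]\label{lem:horizon}
Let $u$ be achronal.
\begin{itemize}
\item[\textbf{(a)}] Either $\psi_u\equiv-\infty$ or $\psi_u$ is a horizon.
\item[\textbf{(b)}] $\psi_u(x)=u(x)$ if and only if a ray calibrated by $u$ starts at $x$.
\item[\textbf{(c)}] Every horizon $\psi\leq u$ satisfies $\psi\leq\psi_u$.
\end{itemize}
\end{lemma}

\begin{proof}
The triangle inequality gives $\psi_u(x')\leq\psi_u(x)+D(x,x')$, so $\psi_u$ is either identically $-\infty$ or finite and achronal. In the second case, take $y_j\to\infty$ realizing \eqref{eq:psi}, and minimizing paths from $x$ to $y_j$ parametrized by the Fermat distance from $x$. A subsequence converges to a curve $\gamma:[0,\infty)\to M$ with $D(\gamma(s),\gamma(s'))=s'-s$ for $s\leq s'$. Since $D(\gamma(s),y_j)\leq D(x,y_j)-s+o(1)$, we get $\psi_u(\gamma(s))\geq\psi_u(x)+s$. Equality holds by achronality, which proves \textbf{(a)}.

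If $\psi_u(x)=u(x)$, then $u(x)+s=\psi_u(\gamma(s))\leq u(\gamma(s))\leq u(x)+s$, so $u$ calibrates $\gamma$. The converse in \textbf{(b)} holds because calibrated rays diverge. Finally, \textbf{(b)} gives $\psi_\psi=\psi$ for every horizon, and \textbf{(c)} follows because \eqref{eq:psi} is monotone in $u$.
\end{proof}

If $u$ is entire spacelike, the graph of $\psi_u$ is its past Cauchy horizon. Indeed, if $t<\psi_u(x)$, the lightlike lift of the above ray starting at $(x,t)$ never meets the graph of $u$. Conversely, if a future inextendible causal curve from $(x,t)$ stays below that graph, then its projection diverges, and $t\leq\psi_u(x)$.

\begin{lemma}[\textbf{Volume growth}]\label{lem:volume}
There is a constant $C$ such that $\Vol(B_R)\leq CR^n$ for all $R>0$.
\end{lemma}

\begin{proof}
We have $\Ric(e,e)\geq nk^2\langle e,e\rangle$ for timelike $e$, so $\Ric\geq0$ on lightlike vectors. Let $p=(o,0)$, let $S$ be the sphere of lightlike vectors $e\in T_p\LL$ with $\langle e,\xi\rangle=-1$, and write $c_e(\lambda)=\exp_p(\lambda e)=(\gamma(\lambda),t(\lambda))$. Since $\xi$ is Killing, $\langle c_e',\xi\rangle=-1$ for all $\lambda$. Hence $t'-\omega(\gamma')=|\gamma'|=\mu^{-2}$, and $t'$ is bounded below by a positive constant.

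Given $y\in B_R$, the point $(y,D(o,y))$ is in the causal future of $p$ but not in its chronological future. Therefore it equals $c_e(\lambda)$ for some $e\in S$, with no conjugate points in $(0,\lambda)$ \cite[Chapter~10]{ON}. Moreover $\lambda\leq C_1R$ for a constant $C_1$.

Let $\mathcal A(\lambda,e)$ be the Jacobian of $e\mapsto c_e(\lambda)$. By the Raychaudhuri equation, $\mathcal A^{1/(n-1)}$ is concave in $\lambda$ up to the first conjugate point, so $\mathcal A\leq\lambda^{n-1}$ there. The contraction of the volume element of $\LL$ with $\xi$ is the pullback of $\mu^{n+1}$ times the volume element of $M$. As $\langle c_e',\xi\rangle=-1$, the Jacobian of $(\lambda,e)\mapsto\pi(c_e(\lambda))$ is $\mu^{-n-1}\mathcal A$. The lemma follows from the area formula.
\end{proof}

\section{The comparison principle}\label{sec:comparison}

Given a constant $H_0>k$, set
\[a=\int_{H_0}^\infty\frac{\df z}{z^2-k^2},\qquad\rho=\frac a{\inf\mu}.\]
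We first show that a graph with mean curvature at least $H_0$ stays close to its horizon.

\begin{lemma}[\textbf{Distance estimate}]\label{lem:hawking}
Let $u$ be achronal on $M$, and spacelike with mean curvature at least $H_0$ on a relatively compact open set $\Omega$. Let $(x,t)\in\LL$ satisfy $u\leq t+D(x,\cdot)$ on $\partial\Omega$. Then every path $\gamma$ from $x$ to a point $y\in\Omega$ satisfies
\[u(y)\leq t+\int_\gamma\omega+\sqrt{\ell(\gamma)^2+\rho^2}.\]
\end{lemma}

\begin{proof}
Suppose not. Parametrize $\gamma$ on $[0,1]$ with constant speed, and lift it to a curve from $p=(x,t)$ to $(y,u(y))$ along which $\df t-\omega$ is constant. This constant exceeds $\sqrt{\ell(\gamma)^2+\rho^2}$, so the lift is timelike and its length exceeds $\rho\inf\mu=a$.

By global hyperbolicity, the Lorentzian distance from $p$ is continuous and is realized by geodesics \cite[Chapter~14]{ON}. It vanishes on the graph over $\partial\Omega$. Hence its maximum on the graph over $\overline\Omega$ exceeds $a$ and is attained at an interior point $q$. A maximizing geodesic from $p$ to $q$ is normal to the graph and has no focal points in its interior \cite[Chapter~10]{ON}. Follow it from $q$ to the past with unit speed. By the Raychaudhuri equation, the mean curvature $z$ of the parallel hypersurfaces, taken with respect to the future normal, satisfies $z'\geq z^2-k^2$ and $z(0)\geq H_0$. Thus there is a focal point at distance at most $a$ from $q$, a contradiction.
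\end{proof}

We will repeatedly use the following condition on a pair of functions $(u,\psi)$:
\begin{equation}\label{eq:star}
u(y)\leq\psi(x)+\int_\gamma\omega+\sqrt{\ell(\gamma)^2+\rho^2}\quad\text{for all }x,y\text{ and all paths }\gamma\text{ from }x\text{ to }y.
\end{equation}
Applied to constant paths and to minimizing paths, it gives
\begin{equation}\label{eq:star2}
u\leq\psi+\rho,\qquad u(y)\leq\psi(x)+D(x,y)+\frac{\rho^2}{2d(x,y)}\quad\text{if }x\neq y.
\end{equation}

\begin{lemma}[\textbf{Graphs stay close to their horizons}]\label{lem:close}
\leavevmode
\begin{itemize}
\item[\textbf{(a)}] If $u$ is entire spacelike with mean curvature at least $H_0$, then $\psi_u$ is a regular horizon and $(u,\psi_u)$ satisfies \eqref{eq:star}.
\item[\textbf{(b)}] If $u$ is achronal, $\psi\leq u$ is a horizon, and $(u,\psi)$ satisfies \eqref{eq:star}, then $\psi_u=\psi$.
\end{itemize}
\end{lemma}

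\begin{proof}
Apply Lemma~\ref{lem:hawking} with $\Omega=B_R$ and $t=\sup_{M\setminus B_R}(u-D(x,\cdot))$, and let $R\to\infty$. This shows that $\psi_u$ is finite and satisfies \eqref{eq:star}. Suppose that $\psi_u$ calibrates a line $\gamma$. Taking $x=\gamma(-s)$ and $y=\gamma(0)$ in \eqref{eq:star2} and letting $s\to\infty$, we get $u(y)=\psi_u(y)$. By Lemma~\ref{lem:horizon}, $u$ calibrates a ray, which is impossible for a spacelike function. This proves \textbf{(a)}.

In \textbf{(b)}, Lemma~\ref{lem:horizon} gives $\psi\leq\psi_u$, and \eqref{eq:star2} gives $\psi_u\leq\psi$.
\end{proof}

We have no uniform bound for $W_u$, even far from the horizon. The next lemma is a substitute for it.

\begin{lemma}[\textbf{Uniformly spacelike approximation}]\label{lem:competitor}
Let $u$ and $\psi$ be achronal functions satisfying \eqref{eq:star}. Let $0<\varepsilon\leq\rho$ and $\theta=\varepsilon^2/(2\rho^2)$. Then there is a locally Lipschitz function $v$ on $U=\{u-\psi>\varepsilon\}$ such that
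\[u-\tfrac\varepsilon2\leq v\leq u,\qquad|\sigma_v|\leq1-\theta\quad\text{almost everywhere.}\]
\end{lemma}

\begin{proof}
Let $L=\rho^2/\varepsilon$, so that $\theta L=\varepsilon/2$, and define $c(\gamma)=(1-\theta)\ell(\gamma)+\int_\gamma\omega$. Consider a path $\gamma$ from $x\in U$ to $y$. If $\ell(\gamma)=L$, then \eqref{eq:star} yields
\[u(y)\leq u(x)-\varepsilon+\int_\gamma\omega+L+\frac{\rho^2}{2L}=u(x)+c(\gamma).\]
If $\ell(\gamma)<L$, achronality yields $u(y)\leq u(x)+c(\gamma)+\varepsilon/2$. Any path contained in $U$ splits into pieces of length $L$ and one shorter piece, so the last inequality holds for all such paths. Therefore
\[v(y)=\inf\bigl\{u(x)+c(\gamma)\ :\ x\in U,\ \gamma\text{ a path in }U\text{ from }x\text{ to }y\bigr\}\]
satisfies $v\geq u-\varepsilon/2$. Constant paths give $v\leq u$. Concatenation gives $v(y')\leq v(y)+c(\gamma)$ for every path $\gamma$ in $U$ from $y$ to $y'$. Hence $v$ is locally Lipschitz and $|\nabla v-\omega|\leq1-\theta$ wherever $v$ is differentiable.
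\end{proof}

\begin{theorem}[\textbf{Comparison principle}]\label{thm:comparison}
Let $u_1$ and $u_2$ be entire spacelike graphs in a $k$-admissible spacetime, with mean curvatures $H_1,H_2\in\mathcal C^\infty(M)$. Assume that $\inf H_1>k$, and that $H_2\leq H_1$ on $\{u_2<u_1\}$. If $u_2\geq\psi_{u_1}$, then $u_2\geq u_1$.
\end{theorem}

\begin{proof}
Take $H_0=\inf H_1$ and $w=u_1-u_2$. By Lemma~\ref{lem:close}, $w\leq u_1-\psi_{u_1}\leq\rho$. Fix $0<\varepsilon\leq\rho$, and let $U$, $\theta$ and $v$ be given by Lemma~\ref{lem:competitor} for $(u_1,\psi_{u_1})$. Note that $\{w>\varepsilon\}\subset U$. It suffices to prove that $w\leq3\varepsilon$.

Write $\sigma_i,W_i,X_i$ for the objects in \eqref{eq:H} associated with $u_i$, and $h_i=\diver X_i$. Then $\inf h_1>0$, $h_2\leq h_1$ on $\{w>0\}$, and $\nabla w=\sigma_1-\sigma_2$ has norm at most $2$.

The function $\Phi(\sigma)=-\sqrt{1-|\sigma|^2}$ on the open unit ball has gradient $\sigma/\sqrt{1-|\sigma|^2}$, and its Hessian is at least the identity. It also satisfies $|\Phi(\sigma_1)-\Phi(\sigma_2)|\leq\sqrt{2|\sigma_1-\sigma_2|}$. By convexity,
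\begin{gather}
\langle X_1-X_2,\nabla w\rangle\geq\mu^n|\nabla w|^2,\label{eq:P1}\\
-\langle X_1,\nabla w\rangle\leq\mu^n\sqrt{2|\nabla w|},\qquad\langle X_2,\nabla w\rangle\leq\mu^n\sqrt{2|\nabla w|}.\label{eq:P2}
\end{gather}
Since $|\sigma_i|^2=1-W_i^{-2}$, we also have
\begin{equation}\label{eq:P3}
\langle X_i,\sigma_i-\zeta\rangle\geq\mu^n\bigl(\tfrac\theta2W_i-1\bigr)\qquad\text{whenever }|\zeta|\leq1-\tfrac\theta2.
\end{equation}

Set $A(s,R)=\{w>s\}\cap B_R$ and $V(s,R)=\Vol A(s,R)$. Fix levels $\varepsilon<s<s'<s''$, and let $R\geq\max\{1,4\rho/\theta\}$. Below, $C$ denotes constants that may depend on everything except $R$.

\smallskip
\noindent\emph{Step 1. Volume controls flux.} Let $\varphi=\varphi(w)$ be $0$ for $w\leq s$, be $1$ for $w\geq s'$, and be affine in between. Put $\chi=\frac\theta2\,d(\cdot,B_R)$, and define on $U$
\[G_1=(u_1-v+\rho-\chi)_+,\qquad G_2=(v-u_2-\chi)_+.\]
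On $\{w>\varepsilon\}$ we have
\[\tfrac\varepsilon2\leq v-u_2\leq\rho\leq u_1-v+\rho\leq2\rho.\]
On this set, therefore, $G_2\leq G_1\leq2\rho$, both functions are positive in $B_R$, and both vanish outside $B_{2R}$. The functions $\varphi G_i$ are Lipschitz with compact support in $U$. Moreover, $h_1G_1-h_2G_2\geq h_1(G_1-G_2)\geq0$ on the support of $\varphi$. Integrating by parts,
\begin{align*}
0&\leq\int\varphi\,(h_1G_1-h_2G_2)\\
&=\int\varphi'\bigl(-G_1\langle X_1,\nabla w\rangle+G_2\langle X_2,\nabla w\rangle\bigr)-\int\varphi\bigl(\langle X_1,\nabla G_1\rangle-\langle X_2,\nabla G_2\rangle\bigr).
\end{align*}
By \eqref{eq:P2}, the first integral in the last line is at most $CV(s,2R)$. Almost everywhere, $\nabla G_i=0$ on $\{G_i=0\}$, whereas
\[\nabla G_1=\sigma_1-(\sigma_v+\nabla\chi)\ \text{ on }\{G_1>0\},\qquad-\nabla G_2=\sigma_2-(\sigma_v-\nabla\chi)\ \text{ on }\{G_2>0\}.\]
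Since $|\sigma_v\pm\nabla\chi|\leq1-\frac\theta2$, inequality \eqref{eq:P3} gives
\[\sum_{i=1}^2\int_{\{G_i>0\}}\varphi\,\mu^n\bigl(\tfrac\theta2W_i-1\bigr)\leq CV(s,2R).\]
We conclude that
\begin{equation}\label{eq:flux}
\int_{A(s',R)}(W_1+W_2)\leq CV(s,2R).
\end{equation}

\noindent\emph{Step 2. The gradient of $w$ is small on average.} Let $0\leq\eta\leq1$ equal $1$ on $B_R$, vanish outside $B_{2R}$, and satisfy $|\nabla\eta|\leq1/R$. Multiply $h_1-h_2\geq0$ by $\eta\,(w-s')_+$ and integrate by parts:
\[\int_{\{w>s'\}}\eta\,\langle X_1-X_2,\nabla w\rangle\leq\frac\rho R\int_{A(s',2R)}|X_1-X_2|.\]
As $|X_i|\leq\mu^nW_i$, it follows from \eqref{eq:P1} and \eqref{eq:flux} that
\begin{equation}\label{eq:energy}
\int_{A(s',R)}|\nabla w|^2\leq\frac CR\,V(s,4R).
\end{equation}

\noindent\emph{Step 3. The gradient of $w$ controls volume.} Let $\widetilde\varphi$ be defined as $\varphi$, with the levels $s',s''$ in place of $s,s'$. Using $\inf h_1>0$ and then \eqref{eq:P2},
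\begin{align*}
V(s'',R)\leq C\int\eta\,\widetilde\varphi\,h_1&=-C\int\eta\,\widetilde\varphi'\langle X_1,\nabla w\rangle-C\int\widetilde\varphi\,\langle X_1,\nabla\eta\rangle\\
&\leq C\int_{A(s',2R)}|\nabla w|^{1/2}+\frac CR\int_{A(s',2R)}W_1.
\end{align*}
By H\"older's inequality and \eqref{eq:energy}, the first integral in the last line is at most $C\bigl(R^{-1}V(s,8R)\bigr)^{1/4}V(s,8R)^{3/4}$. The second one is bounded by \eqref{eq:flux}. Thus, for any two levels $\varepsilon<s<s''$,
\begin{equation}\label{eq:iteration}
V(s'',R)\leq CR^{-1/4}\,V(s,8R).
\end{equation}

\noindent\emph{Step 4. Iteration.} Divide $[2\varepsilon,3\varepsilon]$ into $m=4n+1$ equal intervals and apply \eqref{eq:iteration} to each of them. By Lemma~\ref{lem:volume},
\[V(3\varepsilon,R)\leq CR^{-m/4}\Vol(B_{8^mR})\leq CR^{-1/4}.\]
Letting $R\to\infty$, we see that the open set $\{w>3\varepsilon\}$ has zero volume, so it is empty.
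\end{proof}

\section{Entire graphs with prescribed mean curvature}\label{sec:entire}

Given $H\in\mathcal C^\infty(\LL)$, we say that $u$ has mean curvature $H$ if its mean curvature at $x$ is $H(x,u(x))$. We need two results of Bartnik, which we state for graphs in $\LL$. Neither involves the sign of $H$.

\begin{lemma}[\textbf{Dirichlet problem and gradient estimate}, {\cite[Theorems 4.1 and 3.1]{Bar}}]\label{lem:bartnik}
Let $H\in\mathcal C^\infty(\LL)$, let $\Omega\subset M$ be a smooth relatively compact domain, and let $v$ be entire spacelike.
\begin{itemize}
\item[\textbf{(a)}] There is an achronal function that agrees with $v$ outside $\Omega$ and is spacelike with mean curvature $H$ in $\Omega$.
\item[\textbf{(b)}] For each $\varepsilon>0$ there is a constant $C$ with the following property. If an achronal function $u$ is spacelike with mean curvature $H$ near $\overline\Omega$, and $u<v$ on $\partial\Omega$, then $W_u\leq C$ on $\Omega\cap\{u\geq v+\varepsilon\}$.
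\end{itemize}
\end{lemma}

For \textbf{(a)}, note that the graph of $v$ over $\overline\Omega$ is acausal, and its domain of dependence is relatively compact in the globally hyperbolic spacetime $\LL$. The singular set in \cite{Bar} consists of lightlike segments joining boundary points, so it is empty. Item \textbf{(b)} is Bartnik's interior estimate for the time function $t-v$.

We endow spaces of functions on $M$ with the topology of locally uniform convergence.

\begin{theorem}[\textbf{Classification of entire graphs}]\label{thm:main}
Let $\LL$ be $k$-admissible, and let $H\in\mathcal C^\infty(\LL)$ satisfy $\inf H>k$ and $\partial_tH\geq0$. Then $u\mapsto\psi_u$ is a homeomorphism from the space of entire spacelike graphs with mean curvature $H$ onto the space of regular horizons. Moreover, two such graphs satisfy $u_1\leq u_2$ if and only if $\psi_{u_1}\leq\psi_{u_2}$.
\end{theorem}

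\begin{proof}
Take $H_0=\inf H$. The map is well defined by Lemma~\ref{lem:close}. If $\psi_{u_1}\leq\psi_{u_2}$, then $u_2\geq\psi_{u_1}$, and $H(x,u_2)\leq H(x,u_1)$ wherever $u_2<u_1$. Theorem~\ref{thm:comparison} gives $u_1\leq u_2$. The converse is clear from \eqref{eq:psi}. In particular, the map is injective.

To prove surjectivity, let $\psi$ be a regular horizon. Choose an exhaustion of $M$ by smooth relatively compact domains $\Omega_j$, and entire spacelike functions $v_j$ with $|v_j-\psi|\leq1/j$ on $\overline\Omega_j$. Let $u_j$ be given by Lemma~\ref{lem:bartnik}\textbf{(a)} for $\Omega_j$ and $v_j$. A ray calibrated by $\psi$ that starts at $x\in\Omega_j$ meets $\partial\Omega_j$ at some point $y$, so
\[u_j(x)\geq u_j(y)-D(x,y)\geq\psi(y)-D(x,y)-\tfrac1j=\psi(x)-\tfrac1j.\]
On the other hand, $u_j\leq\psi(x)+\frac1j+D(x,\cdot)$ on $\partial\Omega_j$ for every $x\in M$, so Lemma~\ref{lem:hawking} applies with $t=\psi(x)+\frac1j$. Hence a subsequence of $u_j$ converges to an achronal function $u\geq\psi$ such that $(u,\psi)$ satisfies \eqref{eq:star}. By Lemma~\ref{lem:close}, $\psi_u=\psi$.

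We claim that $u$ is spacelike with mean curvature $H$. First, $u$ calibrates no line: by Lemma~\ref{lem:horizon}\textbf{(b)} we would have $u=\psi$ along it, and $\psi$ is regular. Thus, given $x\in M$, either no ray calibrated by $u$ starts at $x$, or no calibrated curve defined on $(-\infty,0]$ ends at $x$. Time reversal replaces $u$, $\omega$ and $D(x,y)$ with $-u$, $-\omega$ and $D(y,x)$, and exchanges these two cases. The argument below does not use the sign of $H$, so we may assume the first case.

By Lemma~\ref{lem:horizon}\textbf{(b)}, there are $\varepsilon>0$ and a smooth relatively compact domain $\Omega\ni x$ such that
\[u<u(x)-4\varepsilon+D(x,\cdot)\qquad\text{on }\partial\Omega.\]
Let $v$ be an entire spacelike function that differs from the achronal function $u(x)-3\varepsilon+D(x,\cdot)$ by at most $\varepsilon$ on $\overline\Omega$. For large $j$ we have $u_j<v$ on $\partial\Omega$, and $u_j\geq v+\varepsilon$ on a fixed neighborhood of $x$. By Lemma~\ref{lem:bartnik}\textbf{(b)}, the functions $W_{u_j}$ are uniformly bounded on this neighborhood, so \eqref{eq:H} is uniformly elliptic there. The De Giorgi--Nash and Schauder estimates show that $u_j\to u$ smoothly near $x$. This proves the claim, and hence surjectivity.

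It remains to check continuity. Let $u_j$ now be entire solutions and $\psi_j=\psi_{u_j}$. We have $\psi_j\leq u_j\leq\psi_j+\rho$, and all these functions are $2$-Lipschitz. If either sequence converges, then every subsequence of $(u_j,\psi_j)$ has a further subsequence converging to a pair $(u,\psi)$. Here $\psi\leq u$ is a horizon and \eqref{eq:star} holds, so $\psi=\psi_u$. This shows that the map is continuous. If $\psi$ is regular, the proof of the claim shows that $u$ is a solution, necessarily the one with horizon $\psi$. Hence the inverse is continuous too.
\end{proof}

\begin{remark}[\textbf{Lorentzian products}]\label{rem:products}
If $\LL=M\times\R$ and $\Ric_M\geq0$, then $D=d$. The horizons are the $1$-Lipschitz functions that grow with unit slope along some geodesic ray from each point, such as the Busemann functions $\lim_{s\to\infty}(s-d(\cdot,\gamma(s)))$. If a horizon calibrates a line, then $M$ splits along this line as $\R\times M'$ \cite{CG}. The Lipschitz condition then forces the horizon to be the first coordinate plus a constant. Apart from these linear functions, all horizons are regular.
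\end{remark}

\begin{corollary}[\textbf{Prescribed mean curvature in $\LL^{n+1}$}]\label{cor:mink}
Let $H\in\mathcal C^\infty(\R^n)$ satisfy $\inf H>0$. The formula
\[f_u(e)=\lim_{r\to\infty}\bigl(r-u(re)\bigr),\qquad e\in\mathbb S^{n-1},\]
defines a bijection from the entire spacelike graphs with mean curvature $H$ in $\LL^{n+1}$ onto the lower semicontinuous functions $\mathbb S^{n-1}\to\R\cup\{+\infty\}$ that are finite at two or more points.
\end{corollary}

\begin{proof}
For any $1$-Lipschitz $u$ we have $f_u(e)=\sup_x(\langle x,e\rangle-u(x))$, which is lower semicontinuous. The horizon $\langle\cdot,e\rangle-c$ lies below $u$ if and only if it lies below $\psi_u$, so $f_u=f_{\psi_u}$.

If a horizon $\psi$ calibrates the ray from $x$ with direction $e$, then $\psi\geq\psi(x)+\langle\cdot-x,e\rangle$. Hence $\psi=\max_e(\langle\cdot,e\rangle-f_\psi(e))$. Conversely, if $f\not\equiv+\infty$ is lower semicontinuous, then $\psi=\max_e(\langle\cdot,e\rangle-f(e))$ is a horizon, and
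\[r-\psi(re)=\min_{e'}\bigl(r(1-\langle e,e'\rangle)+f(e')\bigr)\longrightarrow f(e).\]
This horizon is affine exactly when $f$ is finite at a single point. We conclude by Theorem~\ref{thm:main} and Remark~\ref{rem:products}.
\end{proof}

For constant $H$, this is the classification in \cite{BSS}. Over a curved base the moduli space can be much smaller. In the next statement, $H$ need not be rotationally symmetric.

\begin{corollary}[\textbf{A sharp uniqueness criterion}]\label{cor:rot}
Let $M=(\R^n,\df r^2+\phi(r)^2g_{\mathbb S^{n-1}})$ have non-negative Ricci curvature, and let $H\in\mathcal C^\infty(M)$ satisfy $\inf H>0$. If $\int_1^\infty\phi^{-2}=\infty$, then $M\times\R$ contains exactly one entire spacelike graph with mean curvature $H$, up to vertical translations. Otherwise it contains an infinite-dimensional family of them.
\end{corollary}

\begin{proof}
Let $0<r(x)<r(y)$ and $I=\int_{r(x)}^{r(y)}\phi^{-2}$. Join $x$ to $y$ by a path parametrized by $r$, with angular speed proportional to $\phi^{-2}$. This gives
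\[0\leq d(x,y)-r(y)+r(x)\leq\frac{\pi^2}{2I}.\]
If the integral diverges, then \eqref{eq:psi} shows that the only horizons are the functions $r+c$, and these are regular.

Suppose that the integral converges. Since $\phi$ is concave and positive, it is non-decreasing. Let $\chi$ be a smooth function on $\mathbb S^{n-1}$ with $|\nabla\chi|\leq\phi(1)$. On $\{r\geq1\}$, the function $r+\chi-\phi(1)^2\int_1^r\phi^{-2}$ has squared gradient at most $(1-b^2)^2+b^2\leq1$, where $b=\phi(1)/\phi(r)$. Its maximum with the constant $1+\max\chi$ extends by that constant to a $1$-Lipschitz function $u$ on $M$. Bounding $\psi_u$ from above by $u$, and from below by means of radial rays in \eqref{eq:psi}, we get
\[\psi_u(r,e)-r\longrightarrow\chi(e)-\phi(1)^2\int_1^\infty\phi^{-2}\qquad\text{uniformly as }r\to\infty.\]
These horizons are pairwise distinct. They are bounded below, hence regular.
\end{proof}

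Now let $M$ be a complete, non-compact, simply connected surface, and let $H,\tau\in\mathcal C^\infty(M)$. By \cite[Theorem~5]{LM}, the entire graphs with mean curvature $H$ in $\EE^3(M,\tau)$ correspond bijectively to the entire spacelike graphs with mean curvature $\tau$ in $\LL^3(M,H)$, both taken up to vertical translations.

\begin{corollary}[\textbf{Bernstein problem in Riemannian Killing submersions}]\label{cor:twin}
\leavevmode
\begin{itemize}
\item[\textbf{(a)}] If $K_M\geq0$ and $\inf|\tau|>0$, then the entire minimal graphs in $\EE^3(M,\tau)$, up to vertical translations, are in bijection with the regular horizons of $M\times\R$, up to additive constants.
\item[\textbf{(b)}] If $\inf|\tau|>0$, then the entire minimal graphs in the generalized Heisenberg space $\EE^3(\R^2,\tau)$, up to vertical translations, are in bijection with the lower semicontinuous functions $\mathbb S^1\to\R\cup\{+\infty\}$ that are finite at two or more points, up to additive constants.
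\item[\textbf{(c)}] Suppose that $\LL^3(M,H)$ is uniform, $K_M+4H^2\geq2|\nabla H|$, and $\inf\tau>(\frac12\sup|\nabla H|)^{1/2}$. Then the entire graphs with mean curvature $H$ in $\EE^3(M,\tau)$, up to vertical translations, are in bijection with the regular horizons of $\LL^3(M,H)$, up to additive constants.
\end{itemize}
\end{corollary}

\begin{proof}
In \textbf{(c)}, the twin spacetime is $k$-admissible with $2k^2=\sup|\nabla H|$, by \eqref{eq:curv}, so Theorem~\ref{thm:main} applies. Item \textbf{(a)} is the case $H=0$, after replacing the twin graph $u$ with $-u$ if $\tau<0$. Item \textbf{(b)} follows in the same way from Corollary~\ref{cor:mink}.
\end{proof}

\begin{remark}[\textbf{On the hypotheses}]
The curvature assumption in Theorem~\ref{thm:main} cannot be dropped. In $\mathbb H^2\times\R$, the entire rotational graph with constant mean curvature $H>0$ satisfies $W_uu'=2H\tanh\frac r2$, so $\psi_u\equiv-\infty$. Likewise, the assumption $\inf H>0$ in Corollary~\ref{cor:mink} cannot be weakened to $H>0$. For $H=(1+|x|^2)^{-1/4}$, the entire radial solution has $1-u'$ of order $1/r$, and again $\psi_u\equiv-\infty$.
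\end{remark}

\section{Complete spacelike surfaces}\label{sec:complete}

The graphs in Theorem~\ref{thm:main} may be incomplete. For instance, the radial graph in $\LL^{n+1}$ with $W_uu'=r+r^3$ has $H\geq1$, and its meridians have finite length. Even entire maximal graphs can be incomplete in $\mathbb H^2\times\R$ \cite{Alb}. We now show that this does not happen in $\LL^3(M,\tau)$ under \eqref{eq:NCC}, if $H$ and $\tau$ are bounded.

In this section $M$ is a complete, non-compact, simply connected surface. The spacetime need not be uniform, so the anti--de Sitter space, where $\tau\neq0$ is constant and $K_M=-4\tau^2$, is included. The use of the second variation along a shortest divergent geodesic follows Fischer-Colbrie \cite{FC}.

\begin{theorem}[\textbf{Entire graphs are complete}]\label{thm:complete}
Assume that $\tau$ is bounded and $K_M+4\tau^2\geq2|\nabla\tau|$. For a connected spacelike surface $\Sigma$ in $\LL^3(M,\tau)$ with bounded mean curvature $H$, the following are equivalent:
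\begin{itemize}
\item[\textbf{(a)}] $\Sigma$ is complete.
\item[\textbf{(b)}] $\Sigma$ is an entire graph.
\end{itemize}
\end{theorem}

\begin{proof}
That \textbf{(a)} implies \textbf{(b)} is \cite[Lemma~11]{LM}. Assume \textbf{(b)}. Let $N$ be the future unit normal and $W=-\langle N,\xi\rangle\geq1$. The tangential part of $\xi$ has norm $\sqrt{W^2-1}$, so every unit tangent vector $e$ satisfies
\begin{equation}\label{eq:projection}
|\df\pi(e)|^2=1+\langle e,\xi\rangle^2\leq W^2.
\end{equation}
Write the principal curvatures as $H\pm\lambda$ with $\lambda\geq0$, and put $b=\sup(|H|+|\tau|)$. Differentiating $W$ and using $\overline\nabla_e\xi=\tau\,e\times\xi$, we obtain $|e(W)|\leq(\lambda+b)W$. By the Gauss equation and \eqref{eq:curv}, the curvature of $\Sigma$ satisfies
\begin{equation}\label{eq:gauss}
K_\Sigma=\overline K(N^\perp)-H^2+\lambda^2\geq\lambda^2-b^2\geq\tfrac12|\nabla^\Sigma\log W|^2-2b^2.
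\end{equation}

Suppose that $\Sigma$ is incomplete. The infimum $L<\infty$ of the lengths of the divergent curves from a given point is attained by a minimizing geodesic. Parametrize it with unit speed as $\gamma:(0,L]\to\Sigma$, so that it diverges as $s\to0$, and let $f=\log W\circ\gamma$. The second variation of length and \eqref{eq:gauss} give
\[\frac12\int f'^2\varphi^2\leq\int\varphi'^2+2b^2\int\varphi^2\]
for every Lipschitz $\varphi$ that vanishes at $L$ and near $0$. Given $0<\varepsilon<L/2$, take $\varphi=\sqrt s$ on $[\varepsilon,L/2]$, affine on $[\varepsilon/2,\varepsilon]$ and on $[L/2,L]$, and zero on $(0,\varepsilon/2]$ and at $L$. We get
\[\int_\varepsilon^{L/2}sf'^2\,\df s\leq\frac12\log\frac1\varepsilon+C,\]
with $C$ independent of $\varepsilon$. Since $2|f'|\leq sf'^2+1/s$, it follows that $f(\varepsilon)\leq\frac34\log\frac1\varepsilon+C$. In other words, $W(\gamma(s))\leq Cs^{-3/4}$.

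By \eqref{eq:projection}, the curve $\pi\circ\gamma$ has finite length, so it converges in $M$ as $s\to0$. As $\Sigma$ is an entire graph, $\gamma$ converges too, a contradiction.
\end{proof}

Together with Theorem~\ref{thm:main} and \eqref{eq:curv}, this determines the moduli space of complete spacelike surfaces.

\begin{corollary}[\textbf{Classification of complete spacelike surfaces}]
Let $\LL^3(M,\tau)$ be uniform, with $\tau$ bounded and $K_M+4\tau^2\geq2|\nabla\tau|$. Let $H\in\mathcal C^\infty(M)$ be bounded, with $\inf H>(\frac12\sup|\nabla\tau|)^{1/2}$. Then taking the past Cauchy horizon is a bijection from the complete connected spacelike surfaces with mean curvature $H\circ\pi$ onto the regular horizons.
\end{corollary}

\end{document}
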